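\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
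\newcommand{\Tor}{\mathsf{Tor}}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\PSL}{PSL}

\title{Fusion category actions on finite C*-algebras and anomalous symmetries of the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which unitary fusion categories act on a given stably finite classifiable C*-algebra. When the algebra is unital, has a unique trace and has finitely generated $\K_0$-group, we show that the only obstructions are those already present for its purely infinite counterpart, together with one evident condition on the trace. For the Jiang--Su algebra $\cZ$ this leads to a local-global principle: a fusion category acts on $\cZ$ if and only if it acts on two UHF algebras of coprime types. As an application, we obtain outer actions on $\cZ$ of infinitely many fusion categories that have no fiber functor. Such anomalous symmetries of $\cZ$ are known to be impossible for groups.
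\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the existence of actions of unitary fusion categories on stably finite simple nuclear C*-algebras. There are two questions behind it.

The first is whether equivariant KK-theory governs existence in the stably finite case, as it does in the purely infinite case. Arano, Kitamura and Kubota \cite{AKK} introduced the Kasparov category of a tensor category $\sC$ as a tool for classifying inclusions of C*-algebras. Kitamura \cite{Kit} then proved that every action on a separable nuclear C*-algebra is $\KK^\sC$-equivalent to an outer action on a Kirchberg algebra. One can therefore build actions on Kirchberg algebras with mapping cones and suspensions, ignoring positivity and simplicity. The standard constructions in the stably finite case, such as those on AF algebras \cite{CHJ} and noncommutative tori \cite{EJ}, start from positive finite dimensional data and leave much less freedom.

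The second is which fusion categories act on the Jiang--Su algebra $\cZ$ \cite{JS}. Since classifiable algebras absorb $\cZ$, these are exactly the categories that act on all classifiable algebras. A fiber functor of $\sC$ gives an action on $\bC$, and hence a non-outer action on any C*-algebra. A category without a fiber functor is called \emph{anomalous}. The basic examples are finite groups twisted by a non-trivial $3$-cocycle class, whose actions were studied by Jones \cite{Jon} and Izumi \cite{Izu}. Evington and Gir\'on Pacheco \cite{EG} proved that none of these acts on $\cZ$. It is thus natural to ask whether $\cZ$ has any anomalous fusion category symmetry.

We answer the first question for unital classifiable algebras $A$ with a unique trace $\tau$ and finitely generated $\K_0(A)$. A module structure on $\K_*(A)$ over the fusion ring comes from an outer action on $A$ if and only if it comes from an action on $A\otimes\cO_\infty$ and each object scales $\tau_*$ by its dimension (Theorem~\ref{thm:finite}). There is no assumption on the fusion category.

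With positivity out of the way, actions can be glued from data at each prime. We show that $\sC$ acts on $\cZ$ if and only if, for every prime $p$, it acts on the UHF algebra whose $\K_0$-group is $\bZ_{(p)}$ (Theorem~\ref{thm:local}).

These local conditions are strictly weaker than the existence of a fiber functor. Let $G$ be a finite group with a cyclic Sylow $p$-subgroup $P$, and let $\sC(G,P)$ be the associated group-theoretical category. It has a fiber functor exactly when $G$ has a subgroup of index $|P|$. We prove that it acts on $\cZ$ exactly when the projective cover of the trivial $\bF_pG$-module has dimension $|P|$ (Theorem~\ref{thm:group}). For $G=\PSL_2(p)$ the second condition always holds, while by a theorem of Galois the first fails for $p\geq13$. Hence $\cZ$ has anomalous symmetries. As far as we know, these are the first examples. We also find a fusion category that acts on $\cO_\infty$ but not on $\cZ$ (Example~\ref{ex:A6}).

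The passage from $A\otimes\cO_\infty$ to $A$ has three steps. The triangulated structure of \cite{AKK} and Kitamura's theorem turn a purely infinite action into an action on a unital mapping torus. Voiculescu's homotopy invariance of quasidiagonality \cite{Voi} then makes this algebra residually finite dimensional, without changing its K-theory. This step adapts ideas of Dadarlat \cite{Dad2} and Dadarlat--Pennig \cite{DP}. Finally, we iterate a version of Jiang and Su's dimension drop algebra $Z_{m,m+1}$ in which the integer $m$ is replaced by a module endofunctor. The use of finite dimensional representations to force simplicity is as in \cite{Dad1}.

Kitamura has recently constructed quantum symmetries of classifiable C*-algebras in \cite{Kit2}. We do not use that preprint and have not compared the constructions in detail. In particular, we claim no novelty for actions on $\cZ$ of categories that do have a fiber functor. We do not treat algebras with several traces, and for a general fusion category we do not reduce the local conditions to a finite algebraic test.

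The paper is arranged as follows. Section~\ref{sec:finite} passes from purely infinite to stably finite actions. Section~\ref{sec:local} proves the local-global principle. Section~\ref{sec:group} treats the categories $\sC(G,P)$. Appendix~\ref{sec:tool} collects the operations on module categories that are used throughout.

\subsection{Notations and Conventions}
\begin{itemize}
\item $\sC$ is a unitary fusion category and $\bZ[\sC]$ is its fusion ring. Sums over $X$ run over the set $\Irr\sC$ of simple objects. The dimension $X\mapsto d_X$ is the only character of $\bZ[\sC]$ that is positive on $\Irr\sC$ \cite[Section~3.3]{EGNO}.
\item As in \cite[Section~2]{AKK}, an \emph{action} on a separable C*-algebra $A$ is a right $\sC$-module structure on the category $\Mod(A)$ of countably generated Hilbert $A$-modules. We then call $A$ a \emph{$\sC$-algebra}. Actions pass to Morita equivalent algebras, and $\K_*(A)$ is a right $\bZ[\sC]$-module. We write $\alpha_X$ for the bimodule $A\otimes X$. The action is \emph{outer} if $X\mapsto\alpha_X$ is fully faithful.
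\item Functors between categories of Hilbert modules are proper $*$-functors, that is, they preserve compact operators. A Hilbert module is \emph{finite} if its identity is compact. If $L$ is finite and full, then $\End(L)$ is a unital $\sC$-algebra with the same module category.
\item \emph{UCT} means separable, nuclear and satisfying the universal coefficient theorem. \emph{Classifiable} means UCT, simple and $\cZ$-stable. \emph{RFD} means residually finite dimensional.
\end{itemize}
Besides \cite{AKK}, the following known results are used repeatedly.
\begin{itemize}
\item[(K)] Every separable nuclear $\sC$-algebra is $\KK^\sC$-equivalent to a unital Kirchberg algebra with an outer action \cite[Theorem~1.1]{Kit}.
\item[(KP)] For unital UCT Kirchberg algebras $A$ and $B$, every graded homomorphism $\K_*(A)\to\K_*(B)$ is induced by a functor $\Mod(A)\to\Mod(B)$, and every isomorphism by a Morita equivalence \cite{Phi}.
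\item[(Cu)] Over a unital Kirchberg algebra $J$, isomorphism classes of non-zero finite modules $L$ correspond bijectively to $\K_0(J)$. For each such $L$, the unitary group of $\End(L)$ maps onto $\K_1(J)$ \cite{Cun}.
\item[(Cl)] For unital classifiable algebras with unique traces, every isomorphism of K-groups that preserves the class of the unit and the pairing with the trace is induced by an isomorphism. This is a case of the classification theorem; see \cite{TWW,CGSTW} and the references there.
\end{itemize}

\section{From purely infinite to stably finite actions}\label{sec:finite}

This section is devoted to the following theorem.

\begin{thm}\label{thm:finite}
Let $A$ be a unital classifiable C*-algebra with a unique tracial state $\tau$, and assume that $\K_0(A)$ is finitely generated. For a $\bZ[\sC]$-module structure on $\K_0(A)$ and $\K_1(A)$, the following are equivalent.
\begin{enumerate}
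\item It is induced by an outer action of $\sC$ on $A$.
\item It is induced by an action of $\sC$ on $A$.
\item It is induced by an action of $\sC$ on $A\otimes\cO_\infty$, and
\begin{equation}\label{eq:trace}
\tau_*(xX)=d_X\,\tau_*(x)\qquad(x\in\K_0(A),\ X\in\Irr\sC).
\end{equation}
\end{enumerate}
\end{thm}

\begin{cor}
Let $p$ be an odd prime and let $\sC$ be the even part of the fusion category of $\mathrm{SU}(2)$ at level $p-2$. For $A$ as above, a $\bZ[\sC]$-module structure on $\K_*(A)$ is induced by an outer action on $A$ if and only if it satisfies \eqref{eq:trace}.
\end{cor}

\begin{proof}
For this $\sC$, every pair of countable $\bZ[\sC]$-modules is the K-theory of an action on a UCT Kirchberg algebra \cite[Theorem~1.4]{Kit}. Apply (KP) and Theorem~\ref{thm:finite}.
\end{proof}

The implication (1)$\Rightarrow$(2) of the theorem is trivial. Assume (2). The trace that $\tau$ induces on $\End(\alpha_X)$ restricts to $c_X\tau$ on $A$, for some $c_X>0$. Since $c$ is a character of $\bZ[\sC]$, we have $c_X=d_X$. Tensoring with $\cO_\infty$ gives (3).

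In the rest of the section we assume (3). We write $K_*$ for the module $\K_*(A)$, and put $u=[1_A]$ and $\rho=\tau_*$. A finite dimensional representation $\sigma$ of a C*-algebra $E$ induces a map $\sigma_*\colon\K_0(E)\to\bZ$. Let $\Sigma(E)\subset\Hom(\K_0(E),\bR)$ be the convex cone generated by these maps.

\begin{df}
A \emph{model} is a unital UCT $\sC$-algebra $E$, together with an identification of $\bZ[\sC]$-modules $\K_*(E)=K_*$, such that $[1_E]=u$ and $\rho$ is an interior point of $\Sigma(E)$.
\end{df}

\subsection{A mapping torus model}

For a unital C*-algebra $D$ and a unital subalgebra $F$, put
\[
\mathrm{Cyl}(F,D)=\{f\in C([0,1],D)\mid f(0)\in F\}.
\]

\begin{lem}\label{lem:torus}
There is a model $E_0$ that is a unital subalgebra of $\mathrm{Cyl}(F,D)$, with $D$ separable and $F$ finite dimensional.
\end{lem}

\begin{proof}
In the finite dimensional space $\Hom(K_0,\bR)$, the inequalities $\lambda(uX)>0$ for $X\in\Irr\sC$ define an open cone. It contains $\rho$ by \eqref{eq:trace}. We can therefore choose $\lambda_1,\dots,\lambda_r\in\Hom(K_0,\bZ)$ in it such that $\rho$ is an interior point of the cone they generate.

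By (KP), the map $(\lambda_i)_i$ is induced by a functor $\Theta\colon\Mod(A\otimes\cO_\infty)\to\Mod(\cO_\infty^{\oplus r})$. Lemma~\ref{lem:sharp} turns it into a module functor $\Theta^\sharp$ with values in $\Ind\cO_\infty^{\oplus r}$. On $\K_0$ this functor is
\[
K_0\to\bZ[\sC]^r,\qquad x\mapsto\Big(\sum_X\lambda_i(x\bar X)[X]\Big)_i .
\]
In particular, $u$ is sent to the class of a finite full object $Y$ of $\Ind\bC^r$.

We now use the triangulated structure and the induction-restriction adjunction of \cite[Section~4.5]{AKK}. The unit of $\cO_\infty$ identifies $\Ind\bC^r$ with $\Ind\cO_\infty^{\oplus r}$ in $\KK^\sC$. Applying (K) to the suspended mapping cone of $\Theta^\sharp$, we obtain a unital UCT Kirchberg $\sC$-algebra $J$ and a distinguished triangle containing
\[
A\otimes\cO_\infty\xrightarrow{\ \Theta^\sharp\ }\Ind\bC^r\xrightarrow{\ g\ }J .
\]
By adjunction, $g$ corresponds to an element of $\K_0(J)^r$. Represent it by non-zero finite modules $P_1,\dots,P_r$. Then $g$ is the class of the faithful module functor $H$ that sends an object $Z$ of the $i$-th copy of $\sC$ to $P_i\otimes Z$. Consequently $A\otimes\cO_\infty$ is $\KK^\sC$-equivalent to the mapping cone $\Tor(H,0)$, compatibly with the morphisms to $\Ind\bC^r$.

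Adding the constant path $H$ defines a module functor
\[
\Tor(H,0)\to\sE_0:=\Tor(H\oplus H,H).
\]
It is the identity on the ideal $SJ$ and on the quotient $\Ind\bC^r$, so it induces an isomorphism on K-theory. Thus $\K_*(\sE_0)=K_*$ as modules.

By exactness, $[HY]=0$ in $\K_0(J)$. Hence (Cu) gives a unitary $w\colon HY\oplus HY\to HY$, and $[Y,w]$ is a finite full object of $\sE_0$. Its class differs from $u$ by an element of the image of $\K_1(J)$. By (Cu) again, we can multiply $w$ by a unitary of $\End(HY)$ to make the difference zero.

Put $E_0=\End([Y,w])$. The component $(i,\one)$ of the quotient $\Ind\bC^r$ is a finite dimensional representation of $E_0$ inducing $\lambda_i$. So $E_0$ is a model. Since $H$ is faithful, \eqref{eq:end} embeds $E_0$ into $\mathrm{Cyl}(\End(Y),\End(HY\oplus HY))$.
\end{proof}

\subsection{Residual finite dimensionality}

The algebra $E_0$ has purely infinite quotients and no faithful trace. We repair this by adding a contractible ideal.

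\begin{lem}\label{lem:RFD}
There is an RFD model.
\end{lem}

\begin{proof}
Let $E_0\subset C:=\mathrm{Cyl}(F,D)$ be as in Lemma~\ref{lem:torus}, and regard $F\subset C$ as constant functions. The endomorphisms $(\gamma_sf)(t)=f(st)$, $s\in[0,1]$, show that $C$ is homotopy equivalent to $F$. Hence $C$ is quasidiagonal \cite{Voi}. That is, there are unital completely positive maps $\psi_j\colon C\to\bM_{k_j}$ that are asymptotically multiplicative and asymptotically isometric. As $F$ is finite dimensional, after discarding finitely many $j$ there are unital $*$-homomorphisms $\pi_j\colon F\to\bM_{k_j}$ with $\|\pi_j-\psi_j|_F\|\to0$.

Define a unital $*$-linear map $\Psi\colon E_0\to\prod_jC([0,1],\bM_{k_j})$ by
\[
\Psi(f)_j(s)=\psi_j(\gamma_sf)-\psi_j(f(0))+\pi_j(f(0)),
\]
and let $I=\bigoplus_jC_0((0,1],\bM_{k_j})$. The map $\Psi$ is asymptotically multiplicative uniformly in $s$, exactly multiplicative at $s=0$, and asymptotically isometric at $s=1$. It is therefore an injective $*$-homomorphism modulo $I$. We obtain a separable unital RFD algebra $D_1=\Psi(E_0)+I$ with $D_1/I=E_0$.

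The algebra $D_1$ carries no action. To get one, form the fibered sum $\sE$ of
\[
\id^\sharp\colon\Mod(E_0)\to\Ind E_0\qquad\text{and}\qquad\Ind D_1\to\Ind E_0 .
\]
It is an extension of $\Mod(E_0)$ by $\Ind I$, whose underlying algebra is nuclear and contractible. Hence $\sE$ is UCT and $\K_*(\sE)=K_*$ as modules.

Every projection $e\in\bM_n(E_0)$ lifts to a projection in $\bM_n(D_1)$. Indeed, we apply functional calculus to $\Psi(e)_j$ for large $j$, and use the constant path $\Psi(e)_j(0)$ for the remaining $j$. So each module $\alpha_{\bar X}$ lifts to a finite $D_1$-module $N_X$. This gives a finite object
\[
L=\Big(E_0,\ \bigoplus_XN_X\boxtimes X\Big)
\]
of $\sE$ with class $u$. The fiber of $N_X$ at $(j,0)$ is the image of the full module $\alpha_{\bar X}$ under a unital representation of $E_0$, so it is non-zero. By continuity, all fibers of $N_X$ are non-zero. Hence $L$ is full.

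The algebra $E=\End(L)$ embeds into $\bigoplus_X\End(N_X)$, because the component at $X=\one$ determines the image in $E_0$. Thus $E$ is RFD. Finally $\Sigma(E)\supset\Sigma(E_0)$, so $E$ is a model.
\end{proof}

\subsection{Dimension drop along a module functor}

Let $E$ be an RFD model, and let $\sigma$ be a non-zero unital finite dimensional representation of $E$. We view $\sigma$ as a functor to Hilbert spaces. Compose $\sigma^\sharp\colon\Mod(E)\to\Ind\bC$ with the module functor $S(Z)=E\otimes Z$. This gives a module endofunctor $T=S\sigma^\sharp$ of $\Mod(E)$, namely
\begin{equation}\label{eq:T}
T(L)=\bigoplus_X\sigma(L\otimes\bar X)\otimes\alpha_X .
\end{equation}

Let $\sE'$ be the mapping torus of the two module functors $\Mod(E)\oplus\Mod(E)\to\Mod(E)$ given by
\[
(L_0,L_1)\mapsto TL_0,\qquad(L_0,L_1)\mapsto L_1\oplus TL_1 .
\]
They agree on pairs of the form $(L\oplus TL,TL)$. We thus have a faithful module functor
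\[
\Phi\colon\Mod(E)\to\sE',\qquad\Phi(L)=[(L\oplus TL,TL),\id].
\]
Since $T(E)$ contains $E$, the finite object $\Phi(E)$ is full. Put $E'=\End(\Phi(E))$. This is a unital UCT $\sC$-algebra, and $\Phi$ embeds $E$ unitally into it. By \eqref{eq:end} it is a $C[0,1]$-algebra. Its fibers at $t=0$, at $0<t<1$ and at $t=1$ are
\begin{equation}\label{eq:fibers}
\End(E\oplus TE),\qquad\End(TE\oplus T^2E),\qquad\End(TE).
\end{equation}
These are corners of matrix algebras over $E$, so $E'$ is RFD.

Let $k\geq1$ be an integer such that, for all $X\in\Irr\sC$, the right module $\alpha_X$ is a summand of $E^{\oplus k}$ and $E$ is a summand of $\alpha_X^{\oplus k}$. Applying $\Phi$ shows that the same $k$ works for $E'$.

\begin{lem}\label{lem:drop}
The following hold.
\begin{enumerate}
\item $\Phi_*\colon\K_*(E)\to\K_*(E')$ is an isomorphism of $\bZ[\sC]$-modules.
\item If $x\in E$ and $\sigma(x)\neq0$, then $\Phi(x)$ is full in $E'$.
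\item There is a tracial state $\theta$ on $E$ such that $\tau'\circ\Phi\geq\theta/(2k^2)$ for every tracial state $\tau'$ on $E'$.
\item Let $X\neq\one$ be simple, and let $\xi\in\alpha_X$ satisfy $\langle\xi,\xi\rangle\geq c^2$ with $c>0$. Then $\|y\,\Phi(\xi)-\Phi(\xi)\,y\|\geq c$ for some contraction $y\in E'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The difference map in \eqref{eq:six} is $(x,y)\mapsto T_*x-(1+T_*)y$. It sends $(-z,-z)$ to $z$, so it is surjective. Hence $\K_*(E')$ is its kernel. This kernel consists of the pairs $((1+T_*)z,T_*z)=\Phi_*z$, and $z$ is recovered as $x-y$.

(2) The summand $X=\one$ of \eqref{eq:T} shows that $\Phi(x)$ contains $\sigma(x)\otimes1_E$ as a direct summand in each of the fibers \eqref{eq:fibers}. So it is full in each fiber. Every irreducible representation of $E'$ factors through a fiber, and the claim follows.

(3) We extend a bounded trace $\phi$ on $E$ to the endomorphisms of all finite modules. Let $\theta_X$ be the character of the representation of $E$ on $\sigma(\alpha_{\bar X})$, and let $\theta$ be the normalization of $\sum_X\theta_X$. By \eqref{eq:T},
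\[
\phi\circ T=\sum_X\phi(1_{\alpha_X})\,\theta_X,\qquad k^{-1}\phi(1)\leq\phi(1_{\alpha_X})\leq k\,\phi(1).
\]
Hence $\phi\circ T\geq k^{-2}\|\phi\circ T\|\,\theta$. The term $X=\one$ also gives $\|\phi\circ T\|\geq\|\phi\|$.

An extreme tracial state of $E'$ factors through a fiber. By \eqref{eq:fibers}, its composition with $\Phi$ is of the form $\phi\circ T$ or $\phi+\phi\circ T$ for a bounded trace $\phi$ on $E$. In either case it dominates $\theta/(2k^2)$. The Krein--Milman theorem gives the claim for all $\tau'$.

(4) Regard $\xi$ as a morphism $E\to E\otimes X$. Let $e\in\End(\sigma^\sharp E)$ be the projection onto the $\one$-isotypic summand, which is non-zero. Since $\Hom(\one,X)=0$, we have $(e\otimes1_X)\,\sigma^\sharp(\xi)\,e=0$. Let $y\in E'$ be a contraction whose value at $t=1$ is $S(e)$. Evaluate the commutator at $t=1$ and multiply it by $S(e)$ on the right. The result is $-T(\xi)S(e)$, which has norm at least $c$.
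\end{proof}

We identify $\K_*(E')$ with $K_*$ by $\Phi_*$. It remains to keep $\rho$ inside the cone.

\begin{lem}\label{lem:Dirichlet}
Let $\sigma_0$ be a unital finite dimensional representation of $E$. Then one can choose $\sigma$ containing $\sigma_0$ such that $E'$ is a model.
\end{lem}

\begin{proof}
Since $\rho$ is an interior point, $\rho-c_0\sigma_{0*}\in\Sigma(E)$ for small $c_0>0$. Thus $\rho=\sum_{i=0}^lc_i\sigma_{i*}$ with $c_i>0$ and unital representations $\sigma_i$. By Dirichlet's theorem on simultaneous approximation, there are arbitrarily large $m$ for which all the numbers $mc_i$ are as close as we wish to integers $n_i\geq1$. Put $\sigma=\bigoplus_i\sigma_i^{\oplus n_i}$, so that $\sigma_*-m\rho$ is as small as we wish.

By \eqref{eq:T} and \eqref{eq:trace}, on $K_0\otimes\bR$ we have
\[
T_*x=m\rho(x)v+\Delta x,\qquad v=\sum_Xd_X\,uX,\qquad\Delta x=\sum_X(\sigma_*-m\rho)(x\bar X)\,uX .
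\]
Note that $\rho(v)=\sum_Xd_X^2>0$. We choose $m$ so that $\Delta$ is small enough for the following: $1+\Delta$ is invertible, $\lambda:=\rho\circ(1+\Delta)^{-1}$ is an interior point of $\Sigma(E)$, and $\lambda(v)>0$. Then
\begin{equation}\label{eq:lambda}
\lambda\circ(1+T_*)=(1+m\lambda(v))\,\rho .
\end{equation}
If a functional $\mu$ satisfies $\mu\circ(1+T_*)=0$, then $\mu\circ(1+\Delta)\in\bR\rho$. Hence $\mu\in\bR\lambda$, and $\mu=0$ by \eqref{eq:lambda}. So $1+T_*$ is invertible.

The fiber of $E'$ at $t=0$ shows that $\Sigma(E')\supset\Sigma(E)\circ(1+T_*)$. By \eqref{eq:lambda}, $\rho$ is an interior point of the latter cone.
\end{proof}

\subsection{The inductive limit}

\begin{proof}[Proof of Theorem~\ref{thm:finite}, {\rm(3)$\Rightarrow$(1)}]
Start with an RFD model $E_1$ from Lemma~\ref{lem:RFD}. We construct RFD models $E_1\subset E_2\subset\cdots$ by $E_{m+1}=E_m'$, choosing the representations as follows. Once $E_j$ is defined, separability gives a sequence $(x_{j,i})_i$ of non-zero elements that meets every non-zero closed ideal of $E_j$. Since $E_m$ is RFD, Lemma~\ref{lem:Dirichlet} lets us choose the $m$-th representation to be non-zero on $x_{j,i}$ for all $i,j\leq m$.

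Let $B$ be the inductive limit. It is a unital UCT $\sC$-algebra. By Lemma~\ref{lem:drop}~(1), $\K_*(B)=K_*$ as modules and $[1_B]=u$.

\emph{Simplicity.} A non-zero closed ideal of $B$ has non-zero intersection with some $E_j$. It therefore contains some $x_{j,i}$, which is full by Lemma~\ref{lem:drop}~(2).

\emph{The trace.} The difference of two tracial states on $E_{m+1}$ can be written as $c(\tau_1-\tau_2)$, where the $\tau_i$ are tracial states and $2c$ is the norm of the difference. By Lemma~\ref{lem:drop}~(3), restriction to $E_m$ multiplies this norm by at most $1-1/(2k^2)$. The integer $k$ does not depend on $m$, so $B$ has at most one tracial state. Since $\rho\in\Sigma(E_m)$ and $\rho(u)=1$, each $E_m$ has a tracial state inducing $\rho$. A cluster point of these gives a tracial state on $B$ inducing $\rho$.

\emph{Outerness.} The center of $B$ is trivial. By Frobenius reciprocity, it suffices to show that $\alpha_X$ has no non-zero central vector $\eta$ when $X\neq\one$ is simple. Such a vector can be normalized so that $\langle\eta,\eta\rangle=1$. Choose $\xi$ at a finite stage with $\|\xi-\eta\|\leq1/4$. Then $\langle\xi,\xi\rangle\geq(3/4)^2$, while $\|y\xi-\xi y\|\leq1/2$ for every contraction $y\in B$. This contradicts Lemma~\ref{lem:drop}~(4).

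The action on $B\otimes\cZ$ is still outer, since the slices of a central vector of $\alpha_X\otimes\cZ$ are central vectors of $\alpha_X$. By (Cl), there is an isomorphism $B\otimes\cZ\cong A$ inducing our identification of K-groups.
\end{proof}

\section{A local-global principle for the Jiang--Su algebra}\label{sec:local}

Suppose that $\K_0(A)$ is isomorphic to a non-zero subgroup of $\bQ$. We say that an action on $A$ is \emph{of Frobenius--Perron type} if every $X$ acts on $\K_0(A)$ by $d_X$. In this case the algebraic integers $d_X$ are rational, hence integers. If $A$ is unital and has a tracial state, every action is of this type, because the classes $[\alpha_X]$ have positive trace.

Let $\cQ$ be the universal UHF algebra, and let $\cQ_{(p)}$ be the UHF algebra with $(\K_0,[1])=(\bZ_{(p)},1)$.

\begin{thm}\label{thm:local}
For a unitary fusion category $\sC$, the following are equivalent.
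\begin{enumerate}
\item $\sC$ has an outer action on $\cZ$.
\item $\sC$ acts on $\cZ$.
\item $\sC$ acts on two UHF algebras with coprime supernatural numbers.
\item For every prime $p$, $\sC$ acts on $\cQ_{(p)}$.
\item For every prime $p$, $\sC$ has an action of Frobenius--Perron type on a UCT algebra with $\K_0=\bZ_{(p)}$ and $\K_1=0$.
\item $\sC$ has an action of Frobenius--Perron type on $\cO_\infty$.
\end{enumerate}
\end{thm}

Our supply of local actions is the following case of the usual construction of actions on AF algebras (cf.~\cite{CHJ}).

\begin{lem}\label{lem:rank.one}
Let $\sM$ be a semisimple unitary $\sC$-module category with finitely many simple objects. Suppose that a module endofunctor $H$ acts on $\K_0(\sM)$ by a matrix of rank one, with positive entries and trace $m$. Then $\sC$ acts on a unital AF algebra with $\K_0\cong\bZ[1/m]$. In particular, condition {\rm(5)} holds at every prime $p\nmid m$.
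\end{lem}

\begin{proof}
Let $L$ be the sum of the simple objects, and take the inductive limit of the algebras $\End(H^jL)$ along $H$. The image of $H_*$ is infinite cyclic, and $H_*$ acts on it by $m$. So the limit has $\K_0\cong\bZ[1/m]$. For the last claim, tensor with $\cQ_{(p)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The implications (1)$\Rightarrow$(2) and (4)$\Rightarrow$(5) are clear, and (2)$\Rightarrow$(3)$\Rightarrow$(4) follow by tensoring with UHF algebras. The implication (6)$\Rightarrow$(1) is Theorem~\ref{thm:finite} for $A=\cZ$.

Assume (5). The $d_X$ are then integers. Put $R=\bigoplus_XX^{\oplus d_X}$ and $N=\sum_Xd_X^2$. The module endofunctor $R\otimes-$ of $\sC$ sends $[Y]$ to $d_Y[R]$, so it has rank one and trace $N$. Lemma~\ref{lem:rank.one} gives a $\sC$-algebra $A_0$ with $\K_0(A_0)=\bZ[1/N]$. For each prime $p\mid N$, let $A_p$ be as in (5). Let $\Lambda$ be the index set consisting of $0$ and these primes.

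Put $D=\cQ\otimes\cO_\infty$ and $P=A_0\otimes D$, so that $\K_0(P)=\bQ$ and $\K_1(P)=0$. The inductive limit defining $A_0$ gives a module functor $\Ind D\to\Mod(P)$, which induces the dimension map $\bQ[\sC]\to\bQ$.

By (K), choose for each $i\in\Lambda$ a unital Kirchberg $\sC$-algebra $B_i$ that is $\KK^\sC$-equivalent to $A_i$. By (KP), the inclusion $\K_0(B_i)\subset\bQ$ is induced by a functor $\Theta_i\colon\Mod(B_i)\to\Mod(D)$. The module functor $\Theta_i^\sharp$ sends $x\in\K_0(B_i)$ to $x[R]$. Composing it with $\Ind D\to\Mod(P)$, we get a module functor $H_i\colon\Mod(B_i)\to\Mod(P)$ that induces $x\mapsto Nx$.

Let $B$ be the mapping cone of the module functor
\[
\Mod(P)\oplus\bigoplus_{i\in\Lambda}\Mod(B_i)\to\bigoplus_{i\in\Lambda}\Mod(P),\qquad(L,(L_i)_i)\mapsto(L\oplus H_iL_i)_i .
\]
By \eqref{eq:six}, after rescaling by $N$, the groups $\K_0(B)$ and $\K_1(B)$ are the kernel and the cokernel of the diagonal map
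\[
\bQ\to\bQ/\bZ[1/N]\oplus\bigoplus_{p\mid N}\bQ/\bZ_{(p)}\cong\bQ/\bZ .
\]
Hence $\K_0(B)=\bZ$ and $\K_1(B)=0$. The action on $B$ is of Frobenius--Perron type, since $\K_0(B)$ embeds into $\K_0(P)$ as a module. As $B$ is UCT, (K) and (KP) give (6).
\end{proof}

\section{Anomalous symmetries from finite groups}\label{sec:group}

Let $G$ be a finite group and let $P$ be a Sylow $p$-subgroup. We write $\sC(G,P)$ for the unitary fusion category of $\bC[P]$-bimodules in the category $\Hilb_G$ of finite dimensional $G$-graded Hilbert spaces \cite[Section~5.1]{AKK}. Let $\Pi_p(G)$ be the projective cover of the trivial $\bF_pG$-module. It is free over $\bF_pP$, so its dimension is a multiple of $|P|$. Groups for which the dimension equals $|P|$ were studied by Malle and Weigel \cite{MW}.

\begin{thm}\label{thm:group}
Let $G$ and $P$ be as above.
\begin{enumerate}
\item If $\dim\Pi_p(G)=|P|$, then $\sC(G,P)$ has an outer action on $\cZ$.
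\item If $P$ is cyclic and $\sC(G,P)$ acts on $\cZ$, then $\dim\Pi_p(G)=|P|$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:PSL}
For every prime $p\geq13$, the fusion category $\sC(\PSL_2(p),\bZ/p)$ has an outer action on $\cZ$ and has no fiber functor.
\end{cor}

\begin{proof}
For $G=\PSL_2(p)$, the module $\Pi_p(G)$ has composition factors of dimensions $1$, $p-2$ and $1$ \cite[Section~7]{Alp}. So Theorem~\ref{thm:group}~(1) applies.

By \cite{Ost}, a fiber functor of $\sC(G,P)$ is given by a subgroup $L$ with $G=PL$, together with a $2$-cocycle on $L$ that is non-degenerate on $P\cap L$. Since $P$ is cyclic, this forces $P\cap L=1$, so $L$ has index $p$. By Galois' theorem \cite[II.8.28]{Hup}, $\PSL_2(p)$ has no subgroup of index $p$ when $p>11$.
\end{proof}

\subsection{Local actions}

The linear system in the next proof is familiar from the study of sharply transitive sets; see \cite{MN}.

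\begin{proof}[Proof of Theorem~\ref{thm:group}~{\rm(1)}]
We check condition (5) of Theorem~\ref{thm:local} at each prime, using Lemma~\ref{lem:rank.one}.

Let $\ell\neq p$ be a prime and let $L$ be a Sylow $\ell$-subgroup of $G$. The category $\Rep(P)$ is a $\sC(G,P)$-module category, and tensoring with a representation of $G$ is a module endofunctor of it. Take the representation $V=\bC[G/L]$. Since $P$ acts freely on $G/L$, the restriction $V|_P$ is a multiple of the regular representation. So the endofunctor acts on $\K_0$ by $[W]\mapsto\dim W\cdot[V|_P]$. This matrix has rank one and positive entries, and its trace $[G:L]$ is prime to $\ell$.

At the prime $p$, we use the category $\sM$ of right $\bC[P]$-modules in $\Hilb_G$. Here $\K_0(\sM)=\bZ[G/P]$, and $G$ acts on $\sM$ by module endofunctors, through left translation. Let $U$ be the all-ones matrix on $\bZ[G/P]$.

Choose a primitive idempotent $\varepsilon\in\bZ_pG$ of augmentation $1$, where $\bZ_p$ denotes the $p$-adic integers. The right module $\varepsilon\bZ_pG$ lifts the projective cover of the trivial module. By assumption, it is free of rank one over $\bZ_pP$. Hence
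\[
\varepsilon\,\bZ_p[G/P]=\varepsilon\bZ_pG\otimes_{\bZ_pP}\bZ_p
\]
has rank one. It contains the sum of all cosets, so it is spanned by this vector. As $\varepsilon$ preserves the augmentation, $[G:P]\,\varepsilon$ acts on $\bZ_p[G/P]$ as $U$.

Thus the integral linear system $\sum_gx_g\,g=U$ has a solution in $\bZ_p$. By the Smith normal form, it has one in $\bZ_{(p)}$. Clear denominators, and add a large multiple of $\sum_gg$, which acts as $|P|\,U$. We obtain integers $x_g\geq0$ with $\sum_gx_g\,g=nU$, where $n>0$ is prime to $p$. (If $P$ is trivial, we simply take all $x_g=1$.) The corresponding direct sum of translations has rank one and positive entries, and its trace $n[G:P]$ is prime to $p$.
\end{proof}

\subsection{The obstruction at \texorpdfstring{$p$}{p}}

\begin{lem}\label{lem:cyclic}
Let a cyclic $p$-group $\Gamma$ act on a separable C*-algebra $A$ with $\K_0(A)=\bZ$ and $\K_1(A)=0$. Suppose that it acts trivially on $\K_0(A)$. Then
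\[
V(A):=\K^\Gamma_0(A;\bF_p)\oplus\K^\Gamma_1(A;\bF_p)
\]
is free of rank one over $\bF_p\hat\Gamma$.
\end{lem}

\begin{proof}
Let $\chi$ generate $\hat\Gamma$, and let $S_n$ be the unit sphere of $\chi^{\oplus n}$. By the Thom isomorphism, the groups $\K^\Gamma_*(C(S_n)\otimes A;\bF_p)$ fit into a long exact sequence with the multiplication by $(1-\chi)^n$ on $V(A)$. Their total dimension is therefore
\begin{equation}\label{eq:Gysin}
\dim\ker(1-\chi)^n+\dim\operatorname{coker}(1-\chi)^n .
\end{equation}

We claim that this number is the same for $A$ as for $\bC$. Let $W\supset S_n$ be the $2n$-skeleton of the standard free $\Gamma$-CW structure on $S_{n+1}$. The integral cohomology of $W/\Gamma$ vanishes in odd degrees. So the Atiyah--Hirzebruch spectral sequence for $\K^\Gamma_*(C(W)\otimes A)$ collapses. Hence there is a class that restricts to a generator of $\K_0(A)$ on each orbit. By induction over cells, multiplication by this class is an isomorphism
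\[
\K^*_\Gamma(S_n;\bF_p)\to\K^\Gamma_*(C(S_n)\otimes A;\bF_p).
\]
This proves the claim.

Now $V(\bC)=\bF_p\hat\Gamma=\bF_p[\chi]/(1-\chi)^{|\Gamma|}$, so \eqref{eq:Gysin} equals $2\min(n,|\Gamma|)$. The case $n=|\Gamma|$ gives $\dim V(A)=|\Gamma|$. The case $n=1$ shows that $1-\chi$ has a single Jordan block on $V(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}~{\rm(2)}]
The categories $\sC(G,P)$ and $\Hilb_G$ are weakly Morita equivalent. By \cite[Section~5]{AKK}, the action on $\cZ$ is therefore Morita equivalent to the canonical action on $P\ltimes B$, for some separable $G$-C*-algebra $B$. Thus $\K_0^P(B)=\bZ$ and $\K_1^P(B)=0$, and the objects of $\sC(G,P)$ act on $\K_0^P(B)$ by their dimensions. We apply this to the characters of $P$, the regular representation of $P$, and the bimodule $\bC[G]$. We find that $\hat P$ acts trivially on $\K_0^P(B)$, and that
\begin{equation}\label{eq:indres}
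\ind_1^P\res^P_1=|P|,\qquad\res^G_P\ind_P^G=[G:P]\qquad\text{on }\K_0^P(B).
\end{equation}

Apply Lemma~\ref{lem:cyclic} to the dual action of $\hat P$ on $P\ltimes B$. By Takesaki--Takai duality, the $\bF_pG$-module $V=\K_0(B;\bF_p)\oplus\K_1(B;\bF_p)$ is free of rank one over $\bF_pP$. It is thus indecomposable. Since $P$ is a Sylow subgroup, it is also projective, hence injective, over $\bF_pG$.

Put $x=\res^G_1\ind_P^G(1)\in\K_0(B)$. This element is $G$-invariant, and $\ind_1^Px=|G|$ by \eqref{eq:indres}. So we can write $x=p^ay$ with $y\notin p\K_0(B)$. The image of $y$ in $\K_0(B;\bF_p)$ is non-zero. Since $V$ is indecomposable, it follows that $\K_1(B;\bF_p)=0$, and so $\K_0(B)$ has no $p$-torsion. Therefore $y$ is $G$-invariant too.

We have shown that the injective module $V$ contains the trivial module. It then contains the injective hull of the trivial module, which is $\Pi_p(G)$. Hence $\dim\Pi_p(G)\leq\dim V=|P|$.
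\end{proof}

\begin{ex}\label{ex:A6}
The Frobenius--Perron condition in Theorem~\ref{thm:local}~(6) cannot be dropped. Let $G$ be the alternating group on six letters and let $p=5$. Let $B$ be the suspended mapping cone of the unital inclusion $\bC\subset\bC^6$, with the permutation action. The group $P$ has one fixed point and one free orbit on the six letters. Hence $\K_0(P\ltimes B)=\bZ$ and $\K_1(P\ltimes B)=0$. By (K) and (KP), $\sC(G,P)$ has an outer action on $\cO_\infty$.

If $\dim\Pi_5(G)$ were $5$, its lift to characteristic zero would have character $1+\psi$, with $\psi$ of degree $4$ and non-trivial on $P$. But $G$ has no non-trivial complex representation of degree less than $5$. By Theorem~\ref{thm:group}~(2), $\sC(G,P)$ does not act on $\cZ$.
\end{ex}

\appendix

\section{Operations on \texorpdfstring{$\sC$}{C}-module categories}\label{sec:tool}

All categories below are of the form $\Mod(A)$ for a separable C*-algebra $A$. We attribute Morita invariant properties of $A$, and its K-theory, to the category.

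\subsection{Fibered sum and mapping torus}

Let $F\colon\sA\to\sB$ be a module functor, and let $\sB'\to\sB$ be the quotient by an invariant ideal $\sI$. Their \emph{fibered sum} \cite[Appendix~A.2]{AKK} is a $\sC$-module category, and is an extension of $\sA$ by $\sI$. An object $L$ of $\sA$, together with a lift of $FL$ to $\sB'$, defines an object of it. After stabilization, the underlying C*-algebra is the ordinary pullback. In particular it is UCT when $\sA$ and $\sI$ are. An object is full if it is non-zero in every irreducible representation of the ideal and of the quotient.

For module functors $F_0,F_1\colon\sA\to\sB=\Mod(B)$, the \emph{mapping torus} $\Tor(F_0,F_1)$ is the fibered sum of
\[
(F_0,F_1)\colon\sA\to\sB\oplus\sB\qquad\text{and}\qquad(\mathrm{ev}_0,\mathrm{ev}_1)\colon\Mod(C([0,1],B))\to\sB\oplus\sB .
\]
The mapping cone of $F$ is $\Tor(F,0)$. The mapping torus is an extension of $\sA$ by the suspension $SB$. It has the usual exact sequence, which is a sequence of $\bZ[\sC]$-modules:
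\begin{equation}\label{eq:six}
\cdots\to\K_{*+1}(\sB)\to\K_*(\Tor(F_0,F_1))\to\K_*(\sA)\xrightarrow{F_{0*}-F_{1*}}\K_*(\sB)\to\cdots .
\end{equation}

A finite object $L$ of $\sA$ and a unitary $w\colon F_0L\to F_1L$ define a finite object $[L,w]$ of the mapping torus, with
\begin{equation}\label{eq:end}
\End([L,w])=\{(x,f)\in\End(L)\oplus C([0,1],\End(F_0L))\mid f(0)=F_0x,\ f(1)=w^*(F_1x)w\}.
\end{equation}
It is full if $L$ and $F_0L$ are. Replacing $w$ by $zw$ changes its class by the image of $\pm[z]\in\K_1(\sB)$. If $H$ is a module functor into $\sA$ and $w\colon F_0H\to F_1H$ is a unitary isomorphism of module functors, then $L\mapsto[HL,w_L]$ is a module functor into the mapping torus.

\subsection{Induction}

For a separable C*-algebra $D$, put $\Ind D=\Mod(D)\boxtimes\sC$, with $\sC$ acting on the second factor from the right. Its objects are the sums $\bigoplus_XN_X\boxtimes X$. Its underlying algebra is a direct sum of copies of $D$ indexed by $\Irr\sC$, and $\K_*(\Ind D)=\K_*(D)\otimes\bZ[\sC]$. Because $\Irr\sC$ is finite, we can also construct module functors \emph{into} $\Ind D$.

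\begin{lem}\label{lem:sharp}
Let $\sA$ be a $\sC$-module category and let $\Theta\colon\sA\to\Mod(D)$ be a functor. Then
\[
\Theta^\sharp(L)=\bigoplus_X\Theta(L\otimes\bar X)\boxtimes X
\]
defines a module functor $\Theta^\sharp\colon\sA\to\Ind D$.
\end{lem}

\begin{proof}
For an object $Y$ of $\sC$, decomposition into simple objects gives
\begin{align*}
\Theta^\sharp(L\otimes Y)&=\bigoplus_{X,Z}\Theta(L\otimes\bar Z)\otimes\Hom(\bar Z,Y\otimes\bar X)\boxtimes X,\\
\Theta^\sharp(L)\otimes Y&=\bigoplus_{X,Z}\Theta(L\otimes\bar Z)\otimes\Hom(X,Z\otimes Y)\boxtimes X .
\end{align*}
Consider the Frobenius isomorphism $\Hom(\bar Z,Y\otimes\bar X)\to\Hom(X,Z\otimes Y)$ defined by standard solutions of the conjugate equations. It is natural in $Y$, is compatible with tensor products in $Y$, and preserves the norms given by the categorical trace. After multiplication by $(d_X/d_Z)^{1/2}$ it becomes a unitary between the multiplicity spaces. These scalars multiply correctly under composition, so the resulting unitaries form a module structure.
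\end{proof}

\subsection{Inductive limit}

Let $E_j$ be unital $\sC$-algebras, and let $\Phi_j\colon\Mod(E_j)\to\Mod(E_{j+1})$ be faithful module functors with $\Phi_j(E_j)=E_{j+1}$. The induced maps
\[
\Hom(E_j,E_j\otimes X)\to\Hom(E_{j+1},E_{j+1}\otimes X)
\]
preserve the bimodule structures, the inner products and the tensor structure. They also send finite frames to frames. Their completed limits therefore define an action of $\sC$ on $\varinjlim E_j$, and the K-theory of this action is the limit of the modules $\K_*(E_j)$.

\end{document}
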